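\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[bookmarks=true]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{introthA}{Theorem \ref{th:main}}
\newtheorem*{introthB}{Theorem \ref{th:unstable}}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\HH}{\mathbb H}
\newcommand{\A}{\mathcal A}
\newcommand{\V}{\mathcal V}
\newcommand{\dA}{\, d\mathcal A}
\newcommand{\dV}{\, d\mathcal V}
\newcommand{\sing}{\Sigma_{\mathrm{sing}}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\sign}{sign}

\begin{document}
\title[The Double Bubble Problem in Hyperbolic Space]{The Standard Double Bubble is the Only Solution to the Double Bubble Problem in Hyperbolic Space}
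\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the least-area way to enclose and separate two prescribed volumes in hyperbolic space $\HH^{n+1}$. Our main result is that every minimizer is a standard double bubble, in every dimension $n+1\geq 2$ and for every pair of volumes. This proves the Double Bubble Conjecture in hyperbolic space.

The proof tests stability with the functions $\la v,N\ra$, where $N$ is the unit normal and $v$ is a constant vector in Minkowski space. For a double bubble of revolution, we write the resulting second variation as the integral of a locally constant potential on the orbit space. A maximum principle shows that this potential is non-positive. Stability then forces it to vanish, and all of the interfaces are totally umbilical.
\end{abstract}
\maketitle

\section*{Introduction}

Let $n\geq 1$. We regard $\HH^{n+1}$ as the upper sheet of the hyperboloid $\la x,x\ra=-1$ in Minkowski space $\mathbb R^{1,n+1}$, and we write $\V$ for its volume and $\A$ for its $n$-dimensional Hausdorff measure.

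A \emph{double bubble} is a pair $E=(E_1,E_2)$ of disjoint sets of finite perimeter, each of finite and positive volume. The complement of their union is the \emph{exterior} $E_0$, and we call $E_0,E_1,E_2$ the \emph{chambers}. A chamber need not be connected. The area of $E$ is $\A(E)=\A(\partial^*E_1\cup\partial^*E_2)$, where $\partial^*$ is the reduced boundary, so a wall between $E_1$ and $E_2$ is counted once. We call $E$ a \emph{minimizer} if no double bubble with the same two volumes has smaller area.

A double bubble is \emph{standard} if it is bounded by three totally umbilical caps that meet at $120^\circ$ along a common $(n-1)$-sphere, the two outer caps being pieces of geodesic spheres. Up to isometry, there is exactly one standard double bubble for each pair of volumes, see Cotton-Freeman \cite{CF}. The Double Bubble Conjecture asserts that it is the only minimizer.

In Euclidean space, the conjecture was proved by Foisy-Alfaro-Brock-Hodges-Zimba \cite{Foisy} for $\mathbb R^2$, by Hutchings-Morgan-Ritor\'e-Ros \cite{HMRR} for $\mathbb R^3$, and by Reichardt \cite{Rei} in all dimensions. Milman-Neeman settled it on spheres \cite{MN2} and settled its analogue in Gaussian space \cite{MN1}.

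Less has been known in hyperbolic space. Cotton-Freeman \cite{CF} treat equal volumes in $\HH^3$. Corneli et al.\ \cite{Cor} extend this, with computer assistance, to the case that the smaller volume is at least $85\%$ of the larger. Boyer-Brown-Loving-Tammen \cite{BBLT} study $\HH^2$ under a connectedness assumption, and Milman-Xu \cite{MX} show that standard bubbles are stable in all dimensions. To our knowledge, the conjecture for arbitrary volumes was open in every dimension. We prove it.

\begin{introthA}
For every $n\geq 1$ and every pair of positive volumes, each minimizer in $\HH^{n+1}$ is a standard double bubble, up to sets of volume zero.
\end{introthA}

The theorem comes from an instability result for double bubbles of revolution. To state it, we use two notions from Section \ref{sc:var}. A \emph{regular equilibrium} is a critical point of $\A(E)-n\kappa_1\V(E_1)-n\kappa_2\V(E_2)$ that has the regularity known for minimizers; the constants $\kappa_1,\kappa_2$ are its \emph{pressures}. For $v\in\mathbb R^{1,n+1}$, we let $Q(v)$ be the second derivative of this functional along the flow of $W_v=\nabla\la x,v\ra$, whose normal speed is $\la v,N\ra$.

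\begin{introthB}
Let $E$ be a regular equilibrium that is invariant under all isometries fixing a geodesic $\gamma$ pointwise. Suppose that $E_0$ is connected and that $\kappa_1,\kappa_2\geq0$. Let $v$ be a unit vector orthogonal to the plane spanned by $\gamma$. Then $W_v$ preserves both volumes to first order, and
\[
Q(v)\leq 0.
\]
If equality holds, then every interface is totally umbilical, and the vector $N-(H/n)x$ lies in the plane spanned by $\gamma$ at every smooth point.
\end{introthB}

Our starting point is the idea that McGonagle-Ross \cite{MR} use to classify stable hyper-surfaces in Gaussian space. There, the functions $\la v,N\ra$ are eigenfunctions of the Jacobi operator with an unstable eigenvalue. One chooses $v$ to meet the volume constraint, and stability turns into rigidity. Milman-Neeman \cite{MN2} use the same functions for clusters on the sphere, where they meet the volume constraints by reflection symmetry. The hyperbolic form of their formula for the second variation is
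\begin{equation}\label{eq:introQ}
Q(v)=\int_\Sigma \la v,N\ra\,\la v,nN-Hx\ra\dA,
\end{equation}
where $\Sigma$ is the union of the interfaces. On the sphere the formula has the opposite sign, and it combines with a second family of variations to give a negative sum of squares. In hyperbolic space that combination is lost.

The new step in this paper is to determine the sign of \eqref{eq:introQ} by itself. Each interface of revolution carries a conserved quantity, its force. The forces balance at the triple junctions, so they are the jumps of a locally constant function $\psi$ on the orbit half-plane. We show that $Q(v)$ is the integral of $\psi$ against a positive weight. We then show that $\psi\leq 0$ by examining the point of a superlevel set that is closest to the axis. This last argument uses that every triple junction touches the exterior, which is special to double bubbles. No bound on the number of components of $E_1$ or $E_2$ is needed.

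Several of the other ingredients are classical. The force is that of Korevaar-Kusner-Meeks-Solomon \cite{KKMS}, and its balancing was applied to Euclidean double bubbles in \cite{HS, HMRR}. For $n=1$, the function $\psi$ is related to the reciprocal figure of a planar foam, see Moukarzel \cite{Mou}. The reflection, sliding, and rolling arguments go back to White, Foisy, and Hutchings, see \cite{Hut}. Relaxing the volume constraints to inequalities is a device from \cite{Foisy} and Wichiramala \cite{Wic}. We include proofs of these steps, so the only result on clusters that we quote is the existence and regularity theorem, Theorem \ref{th:reg}.

\subsection{Conventions and Notation}

The Minkowski product is $\la\cdot,\cdot\ra$, and $x$ is the position vector. A unit vector is one with $\la v,v\ra=1$. It determines the hyper-plane $\{\la x,v\ra=0\}$ of $\HH^{n+1}$ and the reflection across this hyper-plane, which we call the \emph{reflection in $v$}. A double bubble is invariant under an isometry if each of its chambers is.

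We use $A(X,Y)=\la\nabla_XN,Y\ra$ and $H=\Div_\Sigma N$, so a geodesic sphere of radius $r$ has $H=n\coth r$ for the outward normal. We also set
\begin{itemize}
\item $\kappa=H/n$,
\item $c=N-\kappa x$, the quasi-center of \cite{MN2}.
\end{itemize}
Both change sign with $N$. On a connected hyper-surface whose principal curvatures all equal a constant $\kappa$, the vector $c$ is constant and $\la x,c\ra=\kappa$. If $|\kappa|>1$, such a hyper-surface lies on a geodesic sphere whose center is a multiple of $c$.

The letter $C$ is reserved for the force \eqref{eq:force}. We write $\sigma$ for the area of the unit sphere $S^{n-1}$, with $\sigma=2$ when $n=1$.

\subsection{Structure of This Paper}

In Section \ref{sc:var}, we recall the regularity of minimizers and compute $Q(v)$.

In Section \ref{sc:rev}, we construct the potential $\psi$ and control it near the axis. In Section \ref{sc:unstable}, we find its sign and prove Theorem \ref{th:unstable}.

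In Section \ref{sc:sym}, we produce minimizers to which Theorem \ref{th:unstable} applies. In Section \ref{sc:class}, we classify them and prove Theorem \ref{th:main}.

Appendix \ref{sc:relax} shows that the problem with relaxed volume constraints has a solution.

\section{First and Second Variations}\label{sc:var}

We will use the following known theorem. For existence and boundedness, see Almgren \cite{Alm}, Morgan \cite[Chapter 13]{MorBook}, and Resende de Oliveira \cite{Res}. The regularity is due to Almgren \cite{Alm}, together with Morgan \cite{Mor} for $n=1$, Taylor \cite{Tay} for $n=2$, and White, Simon \cite{Sim}, and Colombo-Edelen-Spolaor \cite{CES} in higher dimensions. See \cite{MN2} for an account in Riemannian manifolds.

\begin{theorem}\label{th:reg}
A minimizer exists for every pair of positive volumes. After a change on sets of volume zero, every minimizer has the following properties.
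\begin{enumerate}
\item The chambers are open, and $E_1,E_2$ are bounded. The complement $\Sigma$ of $E_0\cup E_1\cup E_2$ is the closure of $\partial^*E_1\cup\partial^*E_2$, and $\A(\Sigma)=\A(E)$.
\item Outside a closed set $\sing$ of Hausdorff dimension at most $n-2$, which is empty if $n=1$, every point of $\Sigma$ is a smooth point or a triple point. Near a smooth point, $\Sigma$ is a smooth hyper-surface separating two different chambers. Near a triple point, $\Sigma$ consists of three hyper-surfaces that are $C^1$ up to a common boundary, meet there at $120^\circ$, and separate the three chambers.
\end{enumerate}
\end{theorem}

We always use this representative, and we take $\sing$ to be exactly the set of points of $\Sigma$ that are neither smooth nor triple. Next we record the usual consequences of minimality.

\begin{lemma}\label{lm:var}
Let $E$ be a minimizer. There are constants $\kappa_1,\kappa_2$ such that every smooth vector field $X$ of compact support satisfies
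\begin{equation}\label{eq:first}
\int_\Sigma\Div_\Sigma X\dA=n\sum_{i=1}^2\kappa_i\int_{E_i}\Div X\dV.
\end{equation}
If the flow $F_t$ of $X$ preserves both volumes to first order, then
\begin{equation}\label{eq:second}
\frac{d^2}{dt^2}\Big|_{t=0}\Big(\A(F_tE)-n\sum_{i=1}^2\kappa_i\V(F_tE_i)\Big)\geq0.
\end{equation}
Moreover, $E$ lies in a family of double bubbles, smoothly parametrized by their volumes, whose area has gradient $(n\kappa_1,n\kappa_2)$ at $E$.
\end{lemma}

\begin{proof}
No non-trivial combination of the characteristic functions of $E_1$ and $E_2$ is constant. Hence there are compactly supported fields $Y_1,Y_2$ with $\int_{E_i}\Div Y_j\dV=\delta_{ij}$. Move $E$ by the flows of $X,Y_1,Y_2$ for times $t,y_1,y_2$, and let $a(t,y)$ and $V(t,y)\in\mathbb R^2$ be the resulting area and volumes. These functions are smooth, and $\partial_yV(0,0)$ is the identity. Setting $n\kappa_i=\partial_{y_i}a(0,0)$, we get the last assertion from the inverse function theorem.

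The origin minimizes $a$ on the curve $V=V(0,0)$, which has the form $y=y(t)$. So the origin is a critical point of $G=a-n\kappa_1V_1-n\kappa_2V_2$, and this gives \eqref{eq:first}. If $\partial_tV(0,0)=0$, then $y'(0)=0$, and $\partial_t^2G(0,0)=\frac{d^2}{dt^2}|_{t=0}\,G(t,y(t))\geq0$.
\end{proof}

\begin{remark}\label{rm:restore}
Suppose that $E'$ is close to $E$ in $L^1$ and that $\A(E')\leq\A(E)$. By the inverse function theorem, the flows of $Y_1,Y_2$ also restore the volumes of $E'$ to those of $E$. The cost in area is at most a fixed multiple of the error in the volumes.
\end{remark}

A \emph{regular equilibrium} is a double bubble that has properties (1) and (2) of Theorem \ref{th:reg} and satisfies \eqref{eq:first}. Set $\kappa_0=0$, and let $N_{ij}$ be the normal pointing from $E_i$ into $E_j$. By \eqref{eq:first}, the interface between these chambers has $\kappa=\kappa_i-\kappa_j$ with respect to $N_{ij}$. Therefore both sides of \eqref{eq:first} are equal to
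\begin{equation}\label{eq:firstH}
\int_\Sigma H\la X,N\ra\dA.
\end{equation}

Now fix $v\in\mathbb R^{1,n+1}$ and let $u=\la x,v\ra$. On $\HH^{n+1}$, with its metric $g$, we have
\begin{equation}\label{eq:hess}
W_v=\nabla u=v+ux,\qquad \Hess u=u\,g.
\end{equation}
We cut off $W_v$ outside a large ball containing $\Sigma$, and we define $Q(v)$ to be the left side of \eqref{eq:second} for $X=W_v$. We compute it directly from the flow, so the singularities of $\Sigma$ play no role.

\begin{lemma}\label{lm:Q}
For every regular equilibrium and every $v$, we have
\begin{equation}\label{eq:Q}
Q(v)=n\int_\Sigma\la v,N\ra\la v,c\ra\dA.
\end{equation}
\end{lemma}

\begin{proof}
Write $W=W_v$. By \eqref{eq:hess}, for all small $t$,
\[
\frac{d}{dt}\A(F_tE)=n\int_{F_t\Sigma}u\dA,\qquad \frac{d}{dt}\V(F_tE_i)=(n+1)\int_{F_tE_i}u\dV.
\]
We differentiate again and use \eqref{eq:firstH} to get
\begin{align*}
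Q(v)&=n\int_\Sigma\big(|W|^2+nu^2\big)\dA-(n+1)\,n\sum_{i=1}^2\kappa_i\int_{E_i}\Div(uW)\dV\\
&=n\int_\Sigma\big(|W|^2+nu^2\big)\dA-(n+1)\int_\Sigma Hu\la v,N\ra\dA.
\end{align*}
On the other hand, the first variation formula for $X=uW$ reads
\[
\int_\Sigma\big(|W|^2-\la v,N\ra^2+nu^2\big)\dA=\int_\Sigma Hu\la v,N\ra\dA.
\]
Hence $Q(v)=\int_\Sigma(n\la v,N\ra^2-Hu\la v,N\ra)\dA$, which is \eqref{eq:Q}.
\end{proof}

\begin{remark}
The Jacobi operator of an interface is $L=\triangle+|A|^2-n$, and $L\la v,N\ra=-n\la v,c\ra$. This identity takes the place of the eigenfunction equation in \cite{MR}.
\end{remark}

\section{Double Bubbles of Revolution}\label{sc:rev}

Let $v_1,\dots,v_n$ be orthonormal, and let $\gamma$ be the geodesic on which all $\la x,v_a\ra$ vanish. The isometries fixing $\gamma$ pointwise form a copy of $O(n)$. We call a double bubble \emph{axial} if it is invariant under this group. Throughout this section and the next, $E$ is an axial regular equilibrium with connected exterior.

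We use coordinates $s\in\mathbb R$, $\rho>0$, $\omega\in S^{n-1}$ in which
\[
x=(\cosh\rho\cosh s,\ \cosh\rho\sinh s,\ z\omega),\qquad z=\sinh\rho.
\]
The metric is $d\rho^2+\cosh^2\rho\,ds^2+z^2g_{S^{n-1}}$. Let $P=\{\omega=v_1\}$, an open totally geodesic half-plane bounded by $\gamma$. Since $z=\la x,v_1\ra$ on $P$, equation \eqref{eq:hess} gives
\begin{equation}\label{eq:z}
\Hess_Pz=z\,g_P,\qquad \triangle_Pz=2z,\qquad|\nabla z|^2=1+z^2.
\end{equation}

Orbits away from $\gamma$ have dimension $n-1$, so $\sing\subset\gamma$. Hence $\Gamma=\Sigma\cap P$ is a bounded, locally finite network in $P$. Its \emph{edges} are smooth curves, and they meet in threes at $120^\circ$ at its \emph{vertices}. We allow the edges to accumulate at $\gamma$. The components of $P\setminus\Gamma$ are the \emph{faces}. The image of $E_0$ in the orbit space $\overline P$ is open and connected, so $E_0\cap P$ is a single face. The three faces at a vertex belong to three different chambers.

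Consider an edge with unit tangent $T$, unit normal $N$, and curvature $k=A(T,T)$. We write $N_z=\la N,\nabla z\ra$, and we use a prime for the derivative in arc length $l$. The principal curvatures of $\Sigma$ along the orbits equal $N_z/z$. Together with \eqref{eq:z}, this gives
\begin{equation}\label{eq:ode}
n\kappa=k+(n-1)\frac{N_z}{z},\qquad N_z'=kz',\qquad z''=z-kN_z.
\end{equation}
The \emph{force} of the edge with respect to $N$ is
\begin{equation}\label{eq:force}
C=z^{n-1}(N_z-\kappa z)=\frac{z^n}{n}\Big(\frac{N_z}{z}-k\Big).
\end{equation}
It changes sign with $N$.

\begin{lemma}\label{lm:psi}
The force is constant on each edge. There is a function $\psi$ on $P\setminus\Gamma$, constant on each face and zero on $E_0\cap P$, such that
\begin{equation}\label{eq:jump}
\psi(F)-\psi(F')=C
\end{equation}
on each edge, where $N$ points from the face $F$ into the face $F'$.
\end{lemma}

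\begin{proof}
By \eqref{eq:ode}, we have $C'=z^{n-1}z'\big(k+(n-1)N_z/z-n\kappa\big)=0$. At a vertex, $N_{01}+N_{12}+N_{20}=0$, and the three corresponding values of $\kappa$ also sum to zero. So the three forces sum to zero.

Start in $E_0\cap P$, and define $\psi$ by applying \eqref{eq:jump} along a path that avoids the vertices and crosses the edges transversally. The jumps around each vertex cancel and $P$ is simply connected, so the result does not depend on the path.
\end{proof}

Note that $\psi$ vanishes outside a bounded set. The next lemma provides a boundary condition for $\psi$ on the axis.

\begin{lemma}\label{lm:axis}
There is a sequence $r_j\to0$ such that each curve $\{\rho=r_j\}$ contains no vertex, is transverse to the edges, and satisfies
\[
\sup_{\{\rho=r_j\}\setminus\Gamma}|\psi|\to0.
\]
\end{lemma}

\begin{proof}
By Sard's theorem, almost every curve $\{\rho=r\}$ avoids the vertices and is transverse to the edges. It then meets $\Gamma$ in a finite number $m(r)$ of points.

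First let $n=1$. The reflection across $\gamma$ preserves each chamber. It cannot preserve all three sectors at a triple point, so every point of $\Sigma\cap\gamma$ is a smooth point. At such a point the reflection fixes $N$, so $\Sigma$ crosses $\gamma$ orthogonally and the corresponding edge has $C=0$. By compactness, these are the only edges that meet $\{\rho=r\}$ for small $r$. Hence $\psi=0$ on these curves.

Now let $n\geq2$, and set $f=\sqrt{\epsilon^2+z^2}$ on $\HH^{n+1}$. This is smooth because $z^2=\sum_a\la x,v_a\ra^2$. From \eqref{eq:hess}, away from $\gamma$,
\[
f\Hess f=z^2g+dz^2+z^2g_{S^{n-1}}-df^2\geq z^2g_{S^{n-1}}.
\]
The orbits are tangent to $\Sigma$, so $\Div_\Sigma\nabla f\geq(n-1)/f$. Also, $|\nabla f|\leq\cosh\rho$. We apply \eqref{eq:first} and \eqref{eq:firstH} to a cut-off of $\nabla f$ and let $\epsilon\to0$. This gives $\int_\Sigma z^{-1}\dA<\infty$. By the coarea formula,
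\[
\int_0^1m(r)\sinh^{n-2}r\,dr\leq\int_\Gamma z^{n-2}\,dl<\infty.
\]
Since $1/\sinh r$ is not integrable at zero, we can choose admissible $r_j\to0$ with $m(r_j)\sinh^{n-1}r_j\to0$. By \eqref{eq:force}, each jump of $\psi$ along $\{\rho=r_j\}$ is at most a fixed multiple of $\sinh^{n-1}r_j$. As $\psi=0$ at both ends of this curve, the lemma follows.
\end{proof}

\section{Instability of Non-umbilical Double Bubbles}\label{sc:unstable}

We now prove the maximum principle for $\psi$.

\begin{lemma}\label{lm:sign}
If $\kappa_1,\kappa_2\geq0$, then $\psi\leq0$.
\end{lemma}

\begin{proof}
Suppose that $U=\{\psi>t\}$ is non-empty for some $t>0$. By Lemma \ref{lm:axis}, we can choose $j$ such that $U$ meets $\{\rho>r_j\}$ and $\psi<t$ on $\{\rho=r_j\}$. By transversality, $\overline U$ is disjoint from $\{\rho=r_j\}$. So $\overline U\cap\{\rho>r_j\}$ is compact, and $\rho$ attains its minimum on this set at a point $p$. Near $p$ we have $U\subset\{\rho\geq\rho(p)\}$. Since $U$ is a union of faces, $p$ lies on $\Gamma$.

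By \eqref{eq:jump}, an edge that has $U$ on exactly one side satisfies
\begin{equation}\label{eq:positive}
C>0\quad\text{for the normal pointing out of }U.
\end{equation}

Suppose first that $p$ is an interior point of an edge. Then $U$ is on exactly one side, and its outward normal at $p$ is $-\partial_\rho$. So $N_z=-\cosh\rho$. The function $z$ has a local minimum at $p$ along the edge, so \eqref{eq:ode} gives $0\leq z''=\sinh\rho+k\cosh\rho$. Therefore
\[
C=\frac{z^n}{n}\big(-\coth\rho-k\big)\leq\frac{z^n}{n}\big(\tanh\rho-\coth\rho\big)<0.
\]
This contradicts \eqref{eq:positive}.

Suppose next that $p$ is a vertex. Two sectors of $120^\circ$ do not fit in a half-plane, so exactly one of the three sectors at $p$ belongs to $U$. Its tangent cone lies in the half-plane $\{d\rho\geq0\}$. Hence the outward normals of its two sides make angles of at most $60^\circ$ with $-\partial_\rho$, and both have $N_z<0$ at $p$.

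Since $\psi=0$ on the exterior, this sector lies in $E_i$ with $i=1$ or $i=2$. All three chambers meet at $p$, so one of its two sides borders $E_0$. On that side $\kappa=\kappa_i\geq0$, and thus
\[
C=z^{n-1}(N_z-\kappa_iz)<0.
\]
This also contradicts \eqref{eq:positive}.
\end{proof}

\begin{theorem}\label{th:unstable}
Let $E$ be a regular equilibrium that is invariant under all isometries fixing a geodesic $\gamma$ pointwise. Suppose that $E_0$ is connected and that $\kappa_1,\kappa_2\geq0$. Let $v$ be a unit vector orthogonal to the plane spanned by $\gamma$. Then $W_v$ preserves both volumes to first order, and
\[
Q(v)\leq 0.
\]
If equality holds, then every interface is totally umbilical, and the vector $N-(H/n)x$ lies in the plane spanned by $\gamma$ at every smooth point.
\end{theorem}

\begin{proof}
The first variation of $\V(E_i)$ is $(n+1)\int_{E_i}\la x,v\ra\dV$. It vanishes because $E_i$ is invariant under the reflection in $v$.

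On $\Sigma$ we have
\begin{equation}\label{eq:comp}
\la v,N\ra=N_z\la v,\omega\ra,\qquad\la v,c\ra=(N_z-\kappa z)\la v,\omega\ra,\qquad d\A=z^{n-1}\,dl\,d\omega.
\end{equation}
Since $\int_{S^{n-1}}\la v,\omega\ra^2\,d\omega=\sigma/n$, Lemma \ref{lm:Q} becomes
\[
Q(v)=\sigma\int_\Gamma CN_z\,dl,
\]
and the integral converges absolutely.

Only finitely many faces meet $P_j=P\cap\{\rho>r_j\}$. We apply the divergence theorem to $\psi\nabla z$ on the part of each face in $P_j$, and we add the results. Using \eqref{eq:z} and \eqref{eq:jump}, we obtain
\[
2\int_{P_j}\psi z=\int_{\Gamma\cap P_j}CN_z\,dl-\cosh r_j\int_{\{\rho=r_j\}}\psi\,dl,
\]
where the left integral is taken with respect to the area of $P$. The last term tends to zero by Lemma \ref{lm:axis}. By Lemma \ref{lm:sign} and monotone convergence,
\begin{equation}\label{eq:key}
Q(v)=2\sigma\int_P\psi z\leq0.
\end{equation}

If equality holds, then $\psi\equiv0$, and so $C=0$ on every edge. By \eqref{eq:force}, this means that
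\begin{equation}\label{eq:umb}
N_z=\kappa z\quad\text{and}\quad k=\kappa\quad\text{on every edge.}
\end{equation}
So all principal curvatures equal $\kappa$. By \eqref{eq:comp}, $c$ is orthogonal to $v_1,\dots,v_n$.
\end{proof}

\section{Symmetric Minimizers}\label{sc:sym}

To obtain the hypotheses of Theorem \ref{th:unstable}, we work with a stronger notion of minimality. We call $E$ a \emph{relaxed minimizer} if it has the least area among all double bubbles $E'$ with $\V(E_i')\geq\V(E_i)$ for $i=1,2$. Any double bubble with the same volumes as a relaxed minimizer, and with no more area, is again a relaxed minimizer. We will see in the proof of Theorem \ref{th:main} that every minimizer is of this kind.

\begin{lemma}\label{lm:relaxed}
A relaxed minimizer has connected exterior and $\kappa_1,\kappa_2\geq0$.
\end{lemma}

\begin{proof}
If $\kappa_i<0$, the last assertion of Lemma \ref{lm:var} lets us decrease the area by increasing $\V(E_i)$.

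The exterior has exactly one unbounded component. Suppose that it also has a bounded component $D$. Then $\partial D\subset\Sigma$ has positive area, so it contains a smooth point. Near this point, $D$ borders $E_1$ or $E_2$. Adding $D$ to that chamber increases its volume and decreases the area.
\end{proof}

Suppose that a hyper-plane $\Pi$ bisects both volumes of a relaxed minimizer $E$. Let $E^+$ and $E^-$ be the double bubbles obtained by keeping one side of $\Pi$ and reflecting it. They have the same volumes as $E$, and
\[
\A(E^+)+\A(E^-)=2\A(E)-2\A(\Sigma\cap\Pi).
\]
It follows that
\begin{equation}\label{eq:halves}
E^+\text{ and }E^-\text{ are relaxed minimizers, and }\A(\Sigma\cap\Pi)=0.
\end{equation}
Bisecting hyper-planes are found by counting dimensions.

\begin{lemma}\label{lm:bisect}
Let $0\leq m\leq n-1$, and let $E$ be a relaxed minimizer that is invariant under the reflections in orthonormal vectors $v_1,\dots,v_m$. There is a unit vector $v$, orthogonal to these, whose hyper-plane bisects both volumes. The corresponding $E^\pm$ are invariant under the reflections in $v_1,\dots,v_m,v$.
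\end{lemma}

\begin{proof}
The orthogonal complement of $v_1,\dots,v_m$ has dimension at least three. On its non-zero vectors, the map
\[
v\mapsto\Big(\int_{E_1}\sign\la x,v\ra\dV,\ \int_{E_2}\sign\la x,v\ra\dV\Big)
\]
is continuous and odd. By the Borsuk-Ulam theorem, it has a zero $v$. The function $\la x,v\ra$ then changes sign on $\HH^{n+1}$, so $\la v,v\ra>0$ and we may normalize $v$. The last statement holds because the reflections commute.
\end{proof}

\begin{lemma}\label{lm:axial}
A relaxed minimizer that is invariant under the reflections in $n$ orthonormal vectors $v_1,\dots,v_n$ is axial.
\end{lemma}

\begin{proof}
For $n=1$ there is nothing to prove, so let $n\geq2$. The product of the $n$ reflections exchanges the two sides of every hyper-plane $\Pi$ containing $\gamma$. Hence \eqref{eq:halves} holds for every such $\Pi$.

Suppose that $\Sigma$ is transverse to $\Pi$ at a smooth point. Near this point, the boundary of $E^+$ consists of two smooth half-sheets that are mirror images. The first variation formula for $E^+$ has no boundary term, so their conormals cancel. This means that $\Sigma$ is orthogonal to $\Pi$ at the point.

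Consider a rotation field $K=\la x,v_a\ra v_b-\la x,v_b\ra v_a$ with $a\neq b$. Where $K(x)\neq0$, it is normal to a hyper-plane containing both $x$ and $\gamma$. So at the smooth points with $K\neq0$, the continuous function $\la N,K\ra/|K|$ takes only the values $0$ and $\pm1$. Suppose that it equals $\pm1$ at some point. Then the angle of rotation is constant on $\Sigma$ near that point, so an open piece of $\Sigma$ lies in a hyper-plane containing $\gamma$. This contradicts \eqref{eq:halves}.

Therefore $\la N,K\ra=0$ almost everywhere on $\Sigma$, and the flow of $K$ preserves each chamber. These flows and the given reflections generate $O(n)$.
\end{proof}

\begin{corollary}\label{co:umb}
If $E$ is as in Lemma \ref{lm:axial}, then \eqref{eq:umb} holds, and $c$ is orthogonal to $v_1,\dots,v_n$ at every smooth point.
\end{corollary}

\begin{proof}
By Lemmas \ref{lm:relaxed} and \ref{lm:axial}, Theorem \ref{th:unstable} applies. By \eqref{eq:second}, we have $Q(v_1)\geq0$. So equality holds in \eqref{eq:key}.
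\end{proof}

\section{Classification of Minimizers}\label{sc:class}

We begin with the axial case, where it remains to exclude disconnected configurations and chains of bubbles along the axis.

\begin{lemma}\label{lm:network}
Let $E$ be an axial relaxed minimizer.
\begin{enumerate}
\item $\Gamma$ has finitely many edges and no cycles, and each of its components reaches $\gamma$.
\item If $\Gamma$ has a vertex, then $\kappa_1,\kappa_2>1$, and every edge joining two vertices borders $E_0$.
\item Edges meet $\gamma$ orthogonally, and no two ends of edges lie at the same point of $\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:umb}, \eqref{eq:z}, and \eqref{eq:ode}, each edge has constant curvature and satisfies
\begin{equation}\label{eq:zode}
(z')^2=1+(1-\kappa^2)z^2,\qquad z''=(1-\kappa^2)z.
\end{equation}
In particular, an edge that reaches $\gamma$ does so orthogonally. An edge without vertices must have $|\kappa|>1$, since otherwise $|z'|\geq1$ and the edge is unbounded. It is therefore a semicircle centered on $\gamma$. At most three radii can occur and the area is finite, so there are finitely many such edges.

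At a vertex, the three normals make angles of $120^\circ$, so the three values of $N_z^2$ sum to $\frac32|\nabla z|^2$. That is,
\[
\big(\kappa_1^2+\kappa_2^2+(\kappa_1-\kappa_2)^2\big)z^2=\tfrac32(1+z^2).
\]
Hence all vertices have the same value of $z$, and so there are finitely many of them.

Suppose that there is a vertex, and label the chambers so that $0\leq\kappa_1\leq\kappa_2$. The last equation shows that $\kappa_2>0$. Let $T_{ij}$ be the unit tangent with which the edge between $E_i$ and $E_j$ leaves the vertex. Then
\[
\sqrt3\,T_{12}=-N_{10}-N_{20},\qquad\sqrt3\,T_{10}=2N_{20}-N_{10}.
\]
The edge between $E_1$ and $E_2$ starts with $\sqrt3\,z'=-(\kappa_1+\kappa_2)z<0$. By \eqref{eq:zode}, $z$ keeps decreasing along it, so it meets no other vertex and ends on $\gamma$. The edge between $E_1$ and $E_0$ starts with $\sqrt3\,z'=(2\kappa_2-\kappa_1)z>0$. If $\kappa_1\leq1$, then $z$ would increase without bound along it. So $1<\kappa_1\leq\kappa_2$, and (2) is proved.

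A cycle would have to consist of edges bordering $E_0$. On these edges, the normal pointing into $E_0$ has $N_z=\kappa_iz>0$. So $s$ is strictly monotone along any path of such edges, and there is no cycle. This proves (1).

Finally, suppose that two ends lie at the point $s=s_0$ of $\gamma$. Near this point, $\Gamma$ consists of finitely many disjoint graphs $s=s_0+O(\rho^2)$. Consider the region between two consecutive graphs with $\rho<r$, and give the corresponding solid of revolution to the chamber on the other side of the first graph. This removes a wall whose area is comparable to $r^n$. It adds area $O(r^{n+1})$ on the cylinder $\rho=r$, and it changes the volumes by $O(r^{n+2})$. By Remark \ref{rm:restore}, this contradicts minimality for small $r$.
\end{proof}

\begin{lemma}\label{lm:standard}
An axial relaxed minimizer is standard.
\end{lemma}

\begin{proof}
We first show that $\Sigma$ is connected. By Lemma \ref{lm:network}, it has finitely many components, and each of them meets $\gamma$. If there is more than one, translate one component along $\gamma$ until it first touches another. Before the contact, this motion extends to an ambient isotopy that fixes the other components, and the area is constant. The volumes are constant too, because the part of $\partial E_i$ in the moving component is a cycle, and a Killing field has no flux through a cycle.

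By lower semicontinuity of area, the limit at the time of contact is an axial relaxed minimizer. No area can be lost in this limit. So its boundary is the whole union of the components, and they share no arc. A point of contact in $P$ then has at least four arcs issuing from it, contrary to Theorem \ref{th:reg}. A point of contact on $\gamma$ contradicts Lemma \ref{lm:network}(3).

So $\Sigma$ is connected, and $\Gamma$ is a tree. It has a vertex, since a single sphere does not separate three chambers. If it has only one vertex, then its three edges end on $\gamma$, and $E$ is standard.

Suppose that there are at least two vertices, and take an edge $e$ joining two of them. By Lemma \ref{lm:network}(2), $e$ sweeps out part of a geodesic sphere $S$ with center $o\in\gamma$. Let $Z\subset S$ be the zone swept out by a closed arc in the interior of $e$. Then $S\setminus Z$ consists of two caps $D'$ and $D''$. Since $\Gamma$ is a tree, the closure of $\Sigma\setminus Z$ consists of two disjoint compact sets $\Sigma'\supset\partial D'$ and $\Sigma''\supset\partial D''$.

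We roll $\Sigma'$ along $S$. Let $\tau$ be a unit tangent to $\gamma$ at $o$. Let $R_t$ be the rotation by the angle $t$ in the plane of $\tau$ and $v_n$, and let $K$ be its generator. Note that $K$ is tangent to $S$. Choose an $O(n)$-invariant cut-off function $\chi$ that equals $1$ near $\Sigma'$ and $0$ near $\Sigma''$. Let $E^t$ be the image of $E$ under the flow of $\chi K$. For small $t$, its boundary is
\[
R_t\Sigma'\ \cup\ \big(S\setminus(R_tD'\cup D'')\big)\ \cup\ \Sigma''.
\]
So $\A(E^t)=\A(E)$. The derivative of $\V(E_i^t)$ is the flux of $K$ through $\partial E^t_i\cap R_t\Sigma'$. This hyper-surface is a cycle, after we add $R_tD'$ in the case $Z\subset\partial E_i$. Since $K$ is divergence free and tangent to $S$, the flux is zero. Hence $E^t$ is a relaxed minimizer.

Fix a small $t\neq0$. The double bubble $E^t$ is invariant under the reflections in $v_1,\dots,v_{n-1}$. So Lemma \ref{lm:bisect} gives a unit vector $v$ in the span of $o,\tau,v_n$. Applying \eqref{eq:halves} and Corollary \ref{co:umb} to both reflected halves, we find that $\la v,c\ra=0$ at every smooth point of $E^t$.

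On $Z$, the vector $c$ is a non-zero multiple of $o$. Let $c'$ and $c''$ be the values of $c$, for $E$, on edges of $\Sigma'$ and $\Sigma''$ that meet $e$ at its two vertices. They lie in the span of $o$ and $\tau$. Neither is a multiple of $o$, because two normals at a vertex, together with $x$, are linearly independent. Therefore $o$, $c''$, and $R_tc'$ have the same span as $o,\tau,v_n$. The vector $v$ lies in this span and is orthogonal to all three, which is impossible.
\end{proof}

Next we remove the symmetry assumption, one reflection at a time.

\begin{lemma}\label{lm:all}
Every relaxed minimizer is standard.
\end{lemma}

\begin{proof}
We show, by downward induction on $m$, that a relaxed minimizer $E$ invariant under the reflections in $m$ orthonormal vectors is standard. The case $m=n$ follows from Lemmas \ref{lm:axial} and \ref{lm:standard}.

Let $m<n$, and let $\Pi$ be the hyper-plane from Lemma \ref{lm:bisect}. By induction, $E^+$ and $E^-$ are standard. The reflection across $\Pi$ preserves each of their chambers. So $\Pi$ contains their axes, it meets each cap orthogonally in a manifold of dimension $n-1$, and it meets each sphere of triple points in a set of dimension $n-2$, which is empty if $n=1$.

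Fix $i\neq j$. We may choose a point $p\in\Pi$ in the interior of the cap between $E_i^+$ and $E_j^+$ that is neither in $\sing$ nor a triple point of $E^-$. Near $p$, the set $\Sigma$ consists of one smooth half-sheet on the side of $E^+$ and at most one on the side of $E^-$. So $p$ is a smooth point of $\Sigma$, and $\Sigma$ continues across $\Pi$ into the cap between $E_i^-$ and $E_j^-$. By continuity, the two caps have the same $c$ and $\kappa$. They therefore lie on the same umbilical hyper-surface $\{\la x,c\ra=\kappa\}$.

In particular, $E^+$ and $E^-$ have the same two outer spheres, and hence the same sphere of triple points. Removing that sphere from $\{\la x,c\ra=\kappa\}$, we recover each of the two caps as the component containing $p$. So $E^+=E^-=E$.
\end{proof}

\begin{theorem}\label{th:main}
For every $n\geq 1$ and every pair of positive volumes, each minimizer in $\HH^{n+1}$ is a standard double bubble, up to sets of volume zero.
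\end{theorem}

\begin{proof}
Let $I(w)$ be the area of a minimizer with volumes $w=(w_1,w_2)$, and fix volumes $\bar w$. By Lemma \ref{lm:attain}, $I$ attains its minimum over $\{w_1\geq\bar w_1,\ w_2\geq\bar w_2\}$ at some $w$. Every minimizer with volumes $w$ is then a relaxed minimizer, so it is standard by Lemma \ref{lm:all}.

The pressures of a standard double bubble are positive. If $w_i>\bar w_i$ for some $i$, the last assertion of Lemma \ref{lm:var} would let us decrease the area by slightly decreasing $w_i$. This contradicts the choice of $w$. Hence $w=\bar w$, and the theorem follows.
\end{proof}

\appendix

\section{The Relaxed Problem}\label{sc:relax}

The following lemma is a consequence of the continuity of the least area function $I$, see \cite{Res}. Only lower semicontinuity is needed, and we give the short argument.

\begin{lemma}\label{lm:attain}
For any $\bar w_1,\bar w_2>0$, the function $I$ attains its minimum on the set $\{w_1\geq\bar w_1,\ w_2\geq\bar w_2\}$.
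\end{lemma}

\begin{proof}
The linear isoperimetric inequality of $\HH^{n+1}$, applied to $E_1\cup E_2$, gives $I(w)\geq n(w_1+w_2)$. So it suffices to show that $I$ is lower semicontinuous. Let $E^j$ be minimizers with bounded areas, whose volumes $w^j$ converge to $w\in(0,\infty)^2$.

Fix $r>0$, and cover $\HH^{n+1}$ by balls $B$ of radius $r$ with bounded overlap. Suppose that $\V(E^j_i\cap B)\leq\eta\leq\V(B)/2$ for every ball of the cover. The relative isoperimetric inequality gives
\[
w_i^j\leq\eta^{\frac1{n+1}}\sum_B\V(E_i^j\cap B)^{\frac n{n+1}}\leq M\eta^{\frac1{n+1}}\A(E^j),
\]
where $M$ depends only on $n$ and $r$. This is impossible for small $\eta$. So there is $\eta>0$, independent of $j$, such that $E_i^j$ has volume greater than $\eta$ in some ball of radius $r$.

For large $j$, we can now correct the two volumes. If $w_i^j>w_i$, we give to the exterior the part of $E_i^j$ in a suitable ball of radius at most $r$. If $w_i^j<w_i$, we add to $E_i^j$ a distant ball of radius at most $r$. Therefore
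\[
I(w)\leq\liminf_{j\to\infty}I(w^j)+2\A(\partial B).
\]
Letting $r\to0$ finishes the proof.
\end{proof}

\end{document}
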